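# Separation over a prescribed wall for the steady Triple-Deck equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the steady Triple-Deck system, with the subsonic pressure-displacement relation, for an open set of prescribed walls over which the flow separates. The solutions are classical up to the wall, including at the points where the wall shear vanishes, and they contain a closed recirculation bubble. The walls are neighbours of explicit troughs, for which we also identify the depth at which separation begins. The main tool is a new multiplier for the linearized vorticity equation. It combines the convexity weight of hydrostatic theory with a quotient by the velocity, and it gives an estimate without loss of derivatives for both signs of the wall shear.

## 1. Introduction

We study the steady Triple-Deck equations in $\mathbb R\times\mathbb R_+$,
$$u\partial_xu+v\partial_yu-\partial_y^2u=-\partial_xp,\qquad \partial_xu+\partial_yv=0,\qquad \partial_yp=0, \tag{1.1}$$
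with the boundary conditions
$$[u,v]|_{y=0}=0,\qquad \lim_{y\to\infty}(u-y)=A(x)+F(x),\qquad \lim_{x\to\pm\infty}(u-y)=0, \tag{1.2}$$
and the pressure-displacement relation
$$p=|\partial_x|A. \tag{1.3}$$
The only datum is the height $F$ of the wall, which has been flattened by Prandtl's transposition. The pressure $p$ and the displacement $A$ are both unknown. We write $\psi=\int_0^yu$ for the stream function, $\omega=\partial_yu$ for the vorticity, and $\tau=\omega|_{y=0}$ for the wall shear.

In Prandtl's classical theory the pressure is given. The solution is then expected to end in a singularity where $\tau$ reaches zero, as Goldstein predicted [11]. This breakdown was established by Dalibard and Masmoudi [4] and by Shen, Wang and Zhang [18]; see [7] for recent work on the rates. Iyer and Masmoudi [14] constructed reversed flows close to Falkner–Skan profiles, on strips that contain no separation point. See also [3] for related forward-backward problems.

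The Triple-Deck, which goes back to Stewartson [20] and Messiter [17] among others, is meant to cure this breakdown. Once the pressure is free to respond to the displacement, the flow over a given wall should pass regularly through separation. This belief rests on asymptotics and on computations, starting with Catherall and Mangler [2]; see [19] for flows over obstacles.

The rigorous theory has not reached this regime. For the unsteady system, Iyer and Vicol [15] proved analytic well-posedness, and Dietert and Gérard-Varet [5] showed that this is optimal in general. Gérard-Varet, Iyer and Maekawa [9] obtained Gevrey-$\frac32$ linear well-posedness near concave shear flows. For the steady system, Iyer and Maekawa [13] proved the local rigidity of Couette flow when $F=0$. Dong, Wang, Wu and Zhang [6] solved the problem for small $F$ in a strip of finite height. Both steady results concern small perturbations of Couette flow.

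In this paper we solve (1.1)–(1.3) over prescribed walls that are deep enough to cause separation. To describe them, note that $\psi=x^{2/3}f(y/x^{1/3})$ solves (1.1) with no slip and unit shear at infinity when
$$f''''+\tfrac23ff'''=0,\qquad f(0)=f'(0)=0,\qquad f''(\infty)=1. \tag{1.4}$$
We will construct a family $f_\theta$ of solutions, for $0\le\theta\le\theta_1$ with $\theta_1>\pi/2$. It starts from Couette flow at $\theta=0$, and $f_\theta''(0)$ has the sign of $\cos\theta$. The displacement $d(\theta)=\lim_{\xi\to\infty}(f_\theta'(\xi)-\xi)$ vanishes at $\theta=0$ and satisfies $d'<0$. We set
$$d_{**}=d(\theta_1)\;<\;d_*=d(\pi/2)\;<\;0 .$$
Given $g\in C_c^\infty((-1,0))$ with $d_{**}\le g\le0$, define for $x>0$
$$F_\epsilon(x)=x^{1/3}g(\epsilon\log x),\qquad \theta_\epsilon(x)=d^{-1}\big(g(\epsilon\log x)\big),$$
and extend both by zero to $x\le0$. Thus $F_\epsilon$ is a smooth trough supported in $(e^{-1/\epsilon},1)$.

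**Theorem 1.** *Let $g$ be as above and let $N\ge3$. There are $K\in\mathbb N$ and $C,\epsilon_0>0$, and for each $0<\epsilon<\epsilon_0$ there is $\delta_\epsilon>0$, such that the following holds. For every wall*
$$F(x)=\ell^{1/3}(F_\epsilon+F_1)(x/\ell),\qquad 0<\ell<\delta_\epsilon,\qquad \|F_1\|_{H^{K+1}(\mathbb R)}<\delta_\epsilon,$$
*system (1.1)–(1.3) has a solution of class $C^N$ on the closed half-plane, with these properties.*

1. *For all $x\in\mathbb R$ and $y\ge0$,*
$$\big|\omega(\ell x,\ell^{1/3}y)-f''_{\theta_\epsilon(x)}(y/x^{1/3})\big|\le C\epsilon^{1/2},$$
*where the profile is read as $1$ for $x\le0$.*
2. *If $\min g>d_*$, the flow is attached: $\omega>0$ everywhere.*
3. *If $\min g<d_*$, the flow separates and reattaches. One has $\min\tau\le-1/C$, and $\partial_xp>0$ wherever $\tau\le0$. The set $\{\psi<0\}$ is a nonempty bounded region $\{\tau(x)<0,\ 0<y<h(x)\}$. Almost every level set of $\psi$ in it is a finite union of closed streamlines.*
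4. *For fixed $\epsilon$ and $\ell$, the functions $A,p\in L^\infty$ depend in a Lipschitz way on $F_1$.*

**Remark 1.1.** The perturbation $F_1$ is subject to no compatibility or support condition. Regular separation therefore occurs for an open set of walls in $H^{K+1}(\mathbb R)$: the interaction itself selects a pressure for which there is no Goldstein singularity. The solutions are not close to Couette flow, and the strength of the reversed flow is bounded below independently of $\epsilon$ and $\ell$.

**Remark 1.2.** The theorem also holds for the supersonic relation $p=-\partial_xA$; see Section 6. We do not treat arbitrary large walls, the constant $d_{**}$ is not explicit, and we do not claim uniqueness among all solutions.

The main difficulty is the loss of one $x$-derivative in the term $v\partial_y\omega$, in a region where the equation is of forward-backward type. When $\partial_y^2u$ has a sign, the loss disappears upon testing the linearized equation with $w/\partial_y^2u$, where $w$ is the vorticity perturbation [1, 16]. The no-slip condition then leaves a boundary term. In [9] this term is removed by an iteration that converges when the Laplace variable satisfies $\Re\lambda\gg|k|^{2/3}$, which excludes steady flows. Another classical multiplier is $\phi/u$, where $\phi$ is the stream function perturbation [12], but it is singular in reversed flows.

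We combine the two, and test with
$$aw-c\phi,\qquad\text{where}\qquad cu-a\,\partial_y^2u=\tau,\qquad a|_{y=0}=0. \tag{1.5}$$
The first condition removes the loss of derivative. The second removes the boundary term. For the parabola $u=\tau y+y^2/2$ one can take $a=y/2$ and $c=1/y$, independently of $\tau$, and the viscous term turns out to be positive. This is what carries the estimate through separation.

Three further ingredients are borrowed. Similarity solutions such as (1.4) are classical in interactive boundary layer theory [10]. The idea of reaching separation along a slowly varying family of similarity solutions is due to Fraenkel [8], for flows in channels. The change of variables at large $y$ follows [13].

## 2. Outline of the proof

We fix a large integer $K\ge6$. Constants $C,\kappa>0$ may depend on $g$ and $K$, and constants $C_\epsilon$ may also depend on $\epsilon$. The function $\chi$ is smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.

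### 2.1 Similarity profiles

**Lemma 2.1.** *There is a smooth family $f_\theta$, $0\le\theta\le3\pi/4$, of solutions of (1.4), with $f_0=\xi^2/2$, such that*
$$s:=f_\theta''(0)=\frac{\cos\theta}{\Lambda},\qquad b:=f_\theta'''(0)=\frac{\sin\theta}{\Lambda^{4/3}},\qquad f_\theta'''=\frac bE,\qquad E:=\exp\Big(\frac23\int_0^\xi f_\theta\Big),$$
*for a smooth function $\Lambda(\theta)>0$. The function $f_\theta''-1$ and all its derivatives in $(\theta,\xi)$ decay rapidly as $\xi\to\infty$.*

*Proof.* Solve the equation in (1.4) with initial values $(0,0,\cos\theta,\sin\theta)$. Call the solution $\tilde f$, and define $\tilde E$ accordingly. Then $\tilde f'''=\sin\theta/\tilde E\ge0$, so $\tilde f\ge-\xi^2/2$ and the solution is global.

The function $\tilde f''$ is eventually positive. Otherwise $\theta>0$ and $\tilde f\le0$, whence $\tilde f'''\ge\sin\theta>0$, a contradiction. Thus $\tilde f\ge\kappa\xi^2$ for large $\xi$, uniformly in $\theta$ by compactness, and $\tilde f''$ increases to a limit $\Lambda\in(0,\infty)$.

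The derivative $\varphi=\partial_\theta\tilde f$ solves $(\tilde E\varphi''')'=-\frac23\sin\theta\,\varphi$. Since $\xi^3/\tilde E$ is integrable, Gronwall's lemma shows that $\varphi''$ is bounded. Hence $\tilde E\varphi'''$ has polynomial growth. Higher $\theta$-derivatives solve the same equation with sources of polynomial growth, and are treated in the same way. Finally, set $f_\theta(\xi)=\Lambda^{-1/3}\tilde f(\Lambda^{-1/3}\xi)$. ∎

We fix $R_0$ such that $f_\theta'\ge\xi/2$ and $f_\theta\ge1$ for all $\xi\ge R_0$ and all $\theta$. The number $\theta_1$ and a radius $R\ge R_0+1$ will be fixed in Section 3.

### 2.2 Change of variables

Rescale $(x,y,\psi,p,A)$ by the factors $(\ell,\ell^{1/3},\ell^{2/3},\ell^{2/3},\ell^{1/3})$. The wall becomes $F_\epsilon+F_1$, and (1.3) becomes
$$|\partial_x|A=\sigma p,\qquad \sigma=\ell^{4/3}. \tag{2.1}$$
We first regard $D=A+F_1$ as a given small function. We replace $y$ by a variable $\eta$, defined by
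$$y=\eta-\chi\Big(\frac\eta{2R_1}\Big)D(x)-\chi\Big(\frac{\eta}{R_1x^{1/3}}\Big)F_\epsilon(x),\qquad J=\partial_\eta y,\qquad \mathcal D=J^{-1}\partial_\eta. \tag{2.2}$$
Here $R_1\ge R+1$ is fixed, and large enough that $J\ge1/2$. In the variables $(x,\eta)$ we have $u=\mathcal D\psi$ and $\omega=\mathcal D^2\psi$. The vorticity equation and its boundary conditions are
$$\mathcal N(\psi):=\psi_\eta\omega_x-\psi_x\omega_\eta-(\omega_\eta/J)_\eta=0,\qquad \psi=\psi_\eta=0\ \text{ at }\eta=0,\qquad \lim_{\eta\to\infty}(\psi_\eta-\eta)=0. \tag{2.3}$$

The vorticity equation says that $J^{-1}(\psi_\eta u_x-\psi_xu_\eta-\omega_\eta)$ does not depend on $\eta$. For all solutions below, $\eta u_x$, $\omega-1$ and $\omega_\eta$ tend to zero as $\eta\to\infty$. Hence (1.1) holds with
$$\partial_xp=P:=\lim_{\eta\to\infty}\psi_x. \tag{2.4}$$

### 2.3 The two main steps

Let $\mathcal H^j=\dot H^{5/12}\cap\dot H^j(\mathbb R)$ and $\mathcal P^j=\dot H^{-5/18}\cap\dot H^j(\mathbb R)$. Set
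$$\|G\|_{\mathcal G^j}=\|\langle\eta\rangle^{4/3}G\|_{H^j_xL^2_\eta},\qquad \|n\|_{\nu,j}=\|\langle\eta\rangle^\nu\eta\,n_x\|_{H^j_xL^2_\eta}+\|\langle\eta\rangle^\nu n_{\eta\eta}\|_{H^j_xL^2_\eta}.$$
The first proposition describes the flow away from the trough. In it, the term containing $F_\epsilon$ is omitted from (2.2).

**Proposition 1.** *Let $1\le j\le K$, and let $\|D\|_{\mathcal H^{j+1}}+\|G\|_{\mathcal G^j}$ be small. Then the equation $\mathcal N(\psi)=G$, with the boundary conditions of (2.3), has a unique solution for which $n=J(\omega-1)$ is small in the norm $\|\cdot\|_{5/4,j}$. One has*
$$P=-c_0\partial_x^{2/3}D+P_1,\qquad \|n\|_{5/4,j}+\|P_1\|_{\mathcal P^j}\le C\big(\|D\|_{\mathcal H^{j+1}}+\|G\|_{\mathcal G^j}\big),$$
*where $c_0=-3\mathrm{Ai}'(0)>0$ and $\partial_x^{2/3}$ has symbol $(ik)^{2/3}$. The map $(D,G)\mapsto(n,P_1)$ is Lipschitz for these norms. For fixed $D$, the restriction of $n$ to $\{x<x_*\}$ depends only on the restriction of $G$ to that set.*

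Let $\psi_0$ be the solution given by Proposition 1 for $j=K$ and $G=0$. The second proposition continues it across the trough. We fix $\vartheta\in C_c^\infty((1,5))$ with $\vartheta=1$ on $[2,4]$.

**Proposition 2.** *For small $\epsilon$ there is $r_\epsilon>0$ with the following property. If $\|D\|_{\mathcal H^{K+1}}\le r_\epsilon$, then (2.3) has a solution $\psi_1$ on $\{x\le5\}$, equal to $\psi_0$ for $x\le e^{-1/\epsilon}$, such that:*

(a) *for $e^{-1/\epsilon}\le x\le5$ and $\xi=y/x^{1/3}$, one has $|\omega_1-f''_{\theta_\epsilon}(\xi)|\le C\epsilon^{1/2}$, and also $|\partial_\xi\omega_1-f'''_{\theta_\epsilon}(\xi)|\le C\epsilon^{1/2}$ when $\xi\le R_1$;*

(b) *the function $\varpi=\lim_{\eta\to\infty}(\psi_1-\psi_0)$ satisfies $\|\varpi\|_{H^K(-\infty,5)}\le C_\epsilon$;*

(c) *the function $n_1=\vartheta J(\omega_1-\omega_0)$ satisfies $\|n_1\|_{4/3,K-1}\le C\epsilon^{1/2}$;*

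(d) *the map $D\mapsto(\varpi,n_1)$ is Lipschitz, with constant $C_\epsilon$, from the $\mathcal H^K$ norm to the norms of $H^{K-1}$ and $\|\cdot\|_{4/3,K-2}$.*

Section 3 constructs the multiplier. Sections 4 and 5 prove the two propositions. In Section 6 we glue the solutions and solve (2.1) by a contraction.

## 3. Construction of the multiplier

In this section functions depend on $\xi>0$ only. We write $f=f_\theta$ and $w=\phi''$. Let $\varrho=\xi\langle\xi\rangle^3$, and define
$$\mathsf V=\{\phi:\ \phi(0)=\phi'(0)=\phi'(\infty)=0\},\qquad \|\phi\|_{\mathsf V}^2=\int\varrho\,|w'|^2+\langle\xi\rangle^5|w|^2,$$
$$\mathsf W=\{m:\ m(0)=0\},\qquad \|m\|_{\mathsf W}^2=\int\varrho^{-1}|m'|^2+\langle\xi\rangle^{-3}|m|^2.$$
The subspace $\mathsf V_0$ of functions with $w$ in the Schwartz class of $[0,\infty)$ is dense in $\mathsf V$, and $C_c^\infty(0,\infty)$ is dense in $\mathsf W$. By the Hardy and Cauchy–Schwarz inequalities,
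$$\|G\|_{\mathsf W'}\le C\|\xi^{3/2}G\|_{L^2},\qquad \|G'\|_{\mathsf W'}\le\|\varrho^{1/2}G\|_{L^2}, \tag{3.1}$$
$$\frac{|\phi|}{\min(\xi,1)}+|\phi'|+\frac{|w|}{(1+|\log\xi|)^{1/2}}+\|\xi^{3/2}\phi'\|_{L^2}\le C\|\phi\|_{\mathsf V}. \tag{3.2}$$

In the variables $(t,\xi)=(\log x,\,y/x^{1/3})$, the vorticity equation linearized at $f$ is $M_\theta\partial_t\phi+\mathcal E_\theta\phi=0$, where
$$M_\theta\phi=f'w-f'''\phi,\qquad \mathcal E_\theta\phi=-w''-\tfrac23fw'-\tfrac23f'''\phi .$$

Set
$$\Gamma(\xi)=\int_0^\xi\frac{\zeta}{E(\zeta)}\,d\zeta,\qquad \alpha(\xi)=\int_0^\xi\frac{\Gamma(\zeta)}{\zeta^2}\,d\zeta .$$
Then $\alpha$ is increasing and bounded, $\alpha=\xi/2+O(\xi^4)$ near $0$, and $\alpha'=O(\xi^{-2})$ at infinity. Since $(f'/\xi)'=\xi^{-2}\int_0^\xi\zeta f'''$, we have
$$f'/\xi=s+b\alpha. \tag{3.3}$$

The natural weight is $E$. We truncate it, because the flow arriving from upstream decays only algebraically in $y$. For large $R$, define $\mu$ by
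$$\mu(0)=1,\qquad \mu'/\mu=(1-\chi_R)\tfrac23f+\chi_R\tfrac4\xi,\qquad \chi_R=\chi(\xi-R+1).$$
Thus $\mu=E$ on $[0,R]$, and $\mu$ is a multiple of $\xi^4$ on $[R+1,\infty)$. The function
$$\gamma:=\tfrac23f\mu-\mu'=\chi_R\,\mu\,\big(\tfrac23f-\tfrac4\xi\big)$$
is nonnegative and nondecreasing. The multiplier is
$$T_\theta\phi=aw-c\phi,\qquad a=\alpha\mu,\qquad c=\frac1\xi\ \text{ on }(0,R],\qquad c=\frac{s+f'''a}{f'}\ \text{ on }[R,\infty).$$
By (3.3), $c$ is smooth on $(0,\infty)$ and $cf'-f'''a=s$ everywhere, as in (1.5). It follows that
$$\int M_\theta\phi_1\,T_\theta\phi_2=\int f'a\,w_1w_2+s\,\phi_1'\phi_2'-f'''a\,(w_1\phi_2+\phi_1w_2)+f'''c\,\phi_1\phi_2, \tag{3.4}$$
which is **symmetric** in $\phi_1$ and $\phi_2$.

Near the wall, $T_\theta$ is modelled on $\frac\xi2w-\phi/\xi$. With $I_0=\int_0^\xi\zeta^2w'\,d\zeta$, we have
$$\frac w2-\Big(\frac\phi\xi\Big)'=\frac{I_0}{2\xi^2},\qquad \Pi_0(\phi):=\int_0^1w'\frac{I_0}{2\xi^2}=\frac14I_0(1)^2+\int_0^1\frac{I_0^2}{\xi^5}\ge0. \tag{3.5}$$
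Hardy's inequality gives $\int_0^1I_0^2\xi^{-5}\le C\int_0^1\xi|w'|^2$. Together with (3.5), this yields
$$\int_0^1\xi^{-1}\Big|\Big(\frac\xi2w-\frac\phi\xi\Big)'\Big|^2\asymp\int_0^1\xi|w'|^2. \tag{3.6}$$
In particular $T_\theta:\mathsf V\to\mathsf W$ is bounded.

**Lemma 3.1.** *There is $\theta_1\in(\pi/2,3\pi/4)$ such that, for every large $R$, there is $\kappa>0$ with*
$$\mathcal C_\theta(\phi):=\int\mathcal E_\theta\phi\;T_\theta\phi\ge\kappa\|\phi\|_{\mathsf V}^2\qquad\text{for all }0\le\theta\le\theta_1,\ \phi\in\mathsf V_0 .$$

*Proof.* *Step 1: an exact identity.* Let $\theta\le\pi/2$, so that $f,s,b\ge0$. Take $R=\infty$, that is, $\mu=E$, $\gamma=0$ and $c=1/\xi$. Assume that $w$ has compact support in $[0,\infty)$. With $W=Ew$ and $m=\alpha W-\phi/\xi$, we have
$$\mathcal E_\theta\phi=-(W'/E)'+\tfrac23M_\theta\phi .$$
Since $\alpha'=\Gamma/\xi^2$ and $(\phi/\xi)'=\xi^{-2}\int_0^\xi\Gamma'W$, an integration by parts gives
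$$m'=\alpha W'+I/\xi^2,\qquad I=\int_0^\xi\Gamma W' .$$
Using $m(0)=0$, we find
$$-\int\Big(\frac{W'}E\Big)'m=\int\frac\alpha E|W'|^2+\int\frac{II'}{\xi^2E\Gamma}=\int\frac\alpha E|W'|^2-\frac12\int\Big(\frac1{\xi^2E\Gamma}\Big)'I^2 .$$
The last contribution is nonnegative, because $\xi^2E\Gamma$ is increasing. Next, (3.3) gives $M_\theta\phi=s\xi w+b\xi m/E$, so that
$$\int M_\theta\phi\;m=s\int\big(\xi\alpha Ew^2+|\phi'|^2\big)+b\int\frac{\xi m^2}E\ge0 .$$
We conclude that
$$\mathcal C_\theta(\phi)\ge\int\frac\alpha E\,|(Ew)'|^2\qquad(R=\infty,\ \theta\le\pi/2). \tag{3.7}$$

*Step 2: the principal part.* For general $\theta$ and $R$, write $-w''-\frac23fw'=-E^{-1}(Ew')'$ and integrate by parts. This gives $\mathcal C_\theta=\Pi+\Pi_0+\mathcal K$, with
$$\Pi=\int\alpha\mu|w'|^2+\tfrac12(\alpha\gamma)'w^2,\qquad \mathcal K=\int w'\rho-\tfrac23\int f'''\phi\,T_\theta\phi,$$
$$\rho=\alpha'\mu w-(c\phi)'+\tfrac23fc\phi-\mathbf 1_{\xi<1}\frac{I_0}{2\xi^2}.$$
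The following bounds are uniform in $\theta$ and in large $R$. By (3.5), and since $|c|\le C/\xi$ and $|c'|\le C\xi$ for $\xi\ge1$,
$$|\rho|\le C\xi(|w|+|\phi|)\ \text{ on }(0,1),\qquad |\rho|\le C\big(\xi^{-2}\mu|w|+\xi|\phi|+|\phi'|\big)\ \text{ on }(1,\infty). \tag{3.8}$$
Also $|f'''T_\theta\phi|\le C\big(|w|+|\phi|/(\xi E)\big)$.

For large $\xi$ we have $\mu'/\mu\ge4/\xi$, so Hardy's inequality gives $\int_1^\infty\xi^{-2}\mu w^2\le C\Pi$. Moreover $\mu\ge\kappa\xi^7$ on $[1,R+1]$, while $\mu\ge\kappa\xi^4$ and $(\alpha\gamma)'\ge\kappa\xi^5$ on $[R+1,\infty)$. Therefore
$$\|\phi\|_{\mathsf V}^2+\int_1^\infty\xi^{-2}\mu w^2\le C\,\Pi(\phi). \tag{3.9}$$

*Step 3: compactness.* By (3.9), it suffices to find $i$ such that $\mathcal C_\theta\ge\Pi/i$ whenever $R\ge i$ and $\theta\le\pi/2+1/i$. Suppose there is no such $i$. Then there are $R_i\to\infty$, $\theta_i\to\theta\le\pi/2$ and $\phi_i\in\mathsf V_0$, with $\Pi(\phi_i)=1$ and $\mathcal C_{\theta_i}(\phi_i)\le1/i$.

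Along a subsequence, $\phi_i\rightharpoonup\phi$ in $\mathsf V$. Then $w_i\to w$ in $L^1$ and $L^2$, and $\phi_i\to\phi$ uniformly. By (3.8) and (3.9), the functions $(\alpha\mu)^{-1/2}\rho$ converge strongly in $L^2$; their norms on $(L,\infty)$ are $O(L^{-1/2})$. Hence $\mathcal K(\phi_i)\to\mathcal K(\phi)$, where the limit is computed with $R=\infty$.

The forms $\Pi$ and $\Pi_0$ are lower semicontinuous. So, with $R=\infty$,
$$\Pi(\phi)\le1,\qquad 1+\Pi_0(\phi)+\mathcal K(\phi)\le0 .$$
Thus $\phi\ne0$ and $(\Pi+\Pi_0+\mathcal K)(\phi)\le0$. This form is continuous for the norm $\Pi^{1/2}$, so (3.7) extends to $\phi$ by density. It follows that $Ew$ is constant. Since $\int w=0$, we get $\phi=0$, a contradiction. ∎

**Lemma 3.2.** *For $R$ large and $0\le\theta\le\theta_1$, the operator $T_\theta:\mathsf V\to\mathsf W$ is an isomorphism, $M_\theta$ is injective on $\mathsf V$, and $d'(\theta)<0$.*

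*Proof.* Use (3.6) near $0$, and the identity $w=(T_\theta\phi+c\phi)/a$ away from $0$. They bound $\|\phi\|_{\mathsf V}$ by $C\|T_\theta\phi\|_{\mathsf W}$ plus a compact seminorm. Hence $T_\theta$ has closed range.

The equation $a\phi''=c\phi$ has exponents $2$ and $-1$ at the origin. Its regular solution $\phi_1\sim\xi^2$ is convex and increasing on $[0,R]$. For large $R$ the integral $\int_R^\infty\xi|c|/a$ is as small as we like, so $\phi_1'(\infty)\in(0,\infty)$. Thus $T_\theta$ is injective.

Given $m\in C_c^\infty(0,\infty)$, take the solution of $T_\theta\phi=m$ that vanishes near $0$, and subtract a multiple of $\phi_1$ to obtain $\phi'(\infty)=0$. The result belongs to $\mathsf V$. So the range is dense, and $T_\theta$ is an isomorphism.

If $M_\theta\phi=0$, then $f'\phi'-f''\phi=0$. So $\phi$ is a multiple of $f'$ on each interval where $f'\ne0$. On the unbounded interval it vanishes, because $\phi$ is bounded. By convexity $f'$ has at most one positive zero, which is simple. As $\phi\in C^1$, it vanishes identically.

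Finally, $\mathcal E_\theta\partial_\theta f=0$. If $d'(\theta)=0$, then $\partial_\theta f\in\mathsf V_0$, and Lemma 3.1 gives $\partial_\theta f=0$. But $s'=b'=0$ would imply $\cos^2\theta+\frac43\sin^2\theta=0$. So $d'$ never vanishes. Since $d(0)=0$ and $d=\int(f''-1)<0$ for $\theta>0$, we have $d'<0$. ∎

From now on $R$ is fixed.

## 4. Proof of Proposition 1

*Step 1: the linear problem.* For $\Re\lambda\ge0$ and $\lambda\ne0$, consider
$$\lambda\eta n-n''=G,\qquad \int_0^\infty n=D .$$
Put $\mathsf e_\nu(n)=\|\lambda\eta^{\nu+1}n\|_{L^2}+\|\eta^\nu n''\|_{L^2}$. We claim that, for $0\le\nu<3/2$, there is a unique solution with
$$\mathsf e_\nu(n)\le C\big(\|\eta^\nu G\|_{L^2}+|\lambda|^{5/6-\nu/3}|D|\big). \tag{4.1}$$
By scaling we may take $|\lambda|=1$. By the standard asymptotics of Airy functions, the Dirichlet Green function is bounded by
$$C\min(1,\eta,\eta')\,\langle\eta\rangle^{-1/4}\langle\eta'\rangle^{-1/4}\,e^{-\kappa|\eta^{3/2}-\eta'^{3/2}|}.$$
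Schur's test, together with $\eta^{1-\nu}\in L^2(0,1)$, gives $\|\langle\eta\rangle^{\nu+1}n\|_{L^2}\le C\|\eta^\nu G\|_{L^2}$ for the Dirichlet solution. We then adjust $\int n$ by adding a multiple of $3\lambda^{1/3}\mathrm{Ai}(\lambda^{1/3}\eta)$, whose integral is $1$. This proves (4.1).

Taking $\lambda=ik$, we obtain the solution of $\eta n_x-n_{\eta\eta}=G$, $\int n=D$, in the form $n=n_D+\mathcal SG$. Here $n_D$ is the Airy solution, $\int\mathcal SG\,d\eta=0$, and
$$\|n_D\|_{5/4,j}\le C\|D\|_{\mathcal H^{j+1}},\qquad \|\mathcal SG\|_{4/3,j}\le C\|G\|_{\mathcal G^j},\qquad -\int\eta\,\partial_xn_D\,d\eta=-c_0\partial_x^{2/3}D. \tag{4.2}$$
The solution is holomorphic in $\Re\lambda>0$, with the uniform bound (4.1). By the Paley–Wiener theorem, $\mathcal S$ is causal in $x$.

*Step 2: auxiliary bounds.* The following inequalities are elementary for $|k|=1$, and follow for all $k$ by scaling:
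$$\|n\|_{L^\infty}\le C|k|^{-1/12}\mathsf e_{5/4},\qquad \|n\|_{L^1}+\|\eta^{3/2}n'\|_{L^2}\le C|k|^{-5/12}\mathsf e_{5/4},$$
$$\|\eta^{1/4}n'\|_{L^2}\le C\mathsf e_{5/4},\qquad \|k\eta n\|_{L^1}\le C|k|^{5/18}\mathsf e_{4/3}. \tag{4.3}$$
Take the norms in $\eta$ on the Fourier side. Then $\|n\|_{5/4,j}$ controls

- $\|n\|_{L^\infty_\eta}$, $\|n\|_{L^1_\eta}$ and $\|\langle\eta\rangle^{3/2}n_\eta\|_{L^2_\eta}$ in $\mathcal H^j$;
- $\|\eta n_x\|_{L^1_\eta}$, and the $L^2_\eta$ norm of $n_\eta$ on bounded intervals, in $H^j$.

Elements of $\mathcal H^j$ have integrable Fourier transforms. By Young's inequality, $\mathcal H^j$ is an algebra, and multiplication by its elements is bounded on $H^j$.

*Step 3: the nonlinear terms.* In this step $\chi$ stands for $\chi(\eta/2R_1)$. The boundary conditions amount to $\int n=D$, with
$$u=\eta-\chi D+\int_0^\eta n=\eta+(1-\chi)D-\int_\eta^\infty n,\qquad \psi=\int_0^\eta uJ .$$
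By Step 2, $(u-\eta)/\min(\eta,1)$ is controlled in $\mathcal H^jL^\infty_\eta$ by the first formula. By the second formula, $\psi_x$ is controlled in $H^jL^\infty_\eta$. We have
$$\mathcal N(\psi)=\eta n_x-n_{\eta\eta}+\mathcal Q,\qquad \mathcal Q=(u-\eta)n_x-\psi_xn_\eta+\mathcal Q_1 .$$
The first two terms of $\mathcal Q$ belong to $\mathcal G^j$, by Step 2.

The term $\mathcal Q_1$ is supported in $2R_1\le\eta\le4R_1$. Up to factors that are bounded multipliers of $H^j$, it is a sum of the products
$$D_xn,\qquad D\psi_xn,\qquad D\psi_xn_\eta,\qquad Dn_{\eta\eta},\qquad Dn_\eta,\qquad Dn .$$
Each of these has a factor in $H^j$, except the last. For the last, (4.3) and Sobolev embedding give $D\in L^{12}_x$ and $n\in L^{12/5}_x$. So $Dn\in L^2$, and its $x$-derivative is in $H^{j-1}$. Therefore, for small arguments,
$$\|\mathcal Q\|_{\mathcal G^j}\le C\big(\|n\|_{5/4,j}+\|D\|_{\mathcal H^{j+1}}\big)^2,$$
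with the corresponding estimate for differences.

The equation $n=n_D+\mathcal S(G-\mathcal Q)$ is thus solved by contraction, with Lipschitz dependence on $(D,G)$. Causality passes to the Picard iterates, because $\mathcal Q$ is local in $x$.

Finally, an integration by parts in the formula for $\psi$ gives
$$P=-\int\eta\,n_x\,d\eta+\partial_x\Big(D\int\chi n\,d\eta-\frac{D^2}2\Big).$$
The expression in parentheses is in $\mathcal H^{j+1}$, and $\partial_x\mathcal H^{j+1}\subset\mathcal P^j$. The contribution of $\mathcal S(G-\mathcal Q)$ to the first term is in $\mathcal P^j$, by (4.2) and the last bound in (4.3). The contribution of $n_D$ is $-c_0\partial_x^{2/3}D$. ∎

## 5. Proof of Proposition 2

### 5.1 The equation for the remainder

Set $t=\log x$, $z=\eta/x^{1/3}$ and $\psi=x^{2/3}\Psi$. In this section $\mathcal D=J^{-1}\partial_z$, $\theta=\theta_\epsilon(x)$, and $\mathsf V,\mathsf W$ refer to the variable $z$. Let
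$$Z=\partial_t-\tfrac z3\partial_z,$$
which is $x\partial_x$ at fixed $\eta$. With $\Omega=\mathcal D^2\Psi$,
$$x^{2/3}\mathcal N=\Psi_z\,Z\Omega-\big(Z\Psi+\tfrac23\Psi\big)\Omega_z-(\Omega_z/J)_z .$$
We write $H^j\mathsf X$ for the space of $\phi$ with $Z^i\phi\in L^2(\mathbb R_t;\mathsf X)$ for $i\le j$. The flow of $Z$ acts on $L^2\mathsf V$ and $L^2\mathsf W'$ as a strongly continuous group. So the usual one-dimensional Sobolev and product inequalities hold. Moreover $(1+\rho Z)^{-1}$ is uniformly bounded for small $\rho>0$, and converges strongly to the identity as $\rho\to0$.

The approximate solution is
$$\Psi^a=f_\theta(\xi_0),\qquad \xi_0=z-\chi(z/R_1)\,g(\epsilon t).$$
Since $d(\theta)=g(\epsilon t)$, the function $\Psi^a_z-z$ decays rapidly. Hence $V^a=Z\Psi^a+\frac23\Psi^a$ and all its $Z$-derivatives are bounded. This is the purpose of the change of variables (2.2).

Choose $\chi_0\in C_c^\infty((0,8))$ equal to $1$ on $[\frac12e^{-1/\epsilon},5]$. In this section we replace $D$ by $\chi_0D$ in (2.2). Then $J=1$ for $z\le R_1$. Put
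$$\Phi_0=\chi_0x^{-2/3}\big(\psi_0-\tfrac12\eta^2\big),\qquad \Psi^r=\Psi^a+\Phi_0,\qquad \Omega^r=\mathcal D^2\Psi^r,\qquad V^r=V^a+\chi_0x^{1/3}\partial_x\psi_0 .$$
Where $\chi_0=1$ we have $V^r=Z\Psi^r+\frac23\Psi^r$. By Section 4, the following quantities have norm at most $C_\epsilon r_\epsilon$:
$$\frac{\partial_z\Phi_0}{\min(z,1)},\quad \partial_z^2\Phi_0,\quad V^r-V^a\qquad\text{in }H^KL^\infty,$$
$$\langle z\rangle^{3/2}\partial_z^3\Phi_0,\quad \langle z\rangle\partial_z^4\Phi_0,\quad \chi_0z\langle z\rangle\partial_x\partial_\eta^2\psi_0\qquad\text{in }H^KL^2. \tag{5.1}$$
The equation for $\psi_0$ gives the same bound for $\partial_z^4\Phi_0$ and $Z\partial_z^4\Phi_0$ in $L^\infty(\{z\le R_1\})$.

Let $G=-x^{2/3}\mathcal N(x^{2/3}\Psi^r)$ for $e^{-1/\epsilon}\le x\le1$, and $G=0$ elsewhere. Outside the support of $F_\epsilon$, and where $\chi_0=1$, the function $x^{2/3}\Psi^r$ is the exact solution $\psi_0$. So no discontinuity is introduced. Define
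$$[G]=\sup_t\sum_{i\le1}\Big(\|Z^iG\|_{L^\infty(0,R_1)}+\|z^{3/2}Z^iG\|_{L^2}\Big).$$
When $D=0$,
$$G=-J\,\partial_t\theta\,\big(f'\partial_\theta f''-f'''\partial_\theta f\big)(\xi_0).$$
This is $O(\epsilon)$, decays rapidly in $z$, and is supported in a $t$-interval of length $1/\epsilon$.

For general $D$, subtract this expression and the equation satisfied by $\psi_0$. Each remaining term contains one factor from $\Psi^a-z^2/2$ or $g$, and one factor from $\Phi_0$ or $D$. These terms are bounded by (3.1) and (5.1). The one with the slowest decay is $V^a\partial_z^3\Phi_0$, which lies in $L^2(z^3dz)$. Choosing $r_\epsilon$ with $C_\epsilon r_\epsilon\le\epsilon$, we obtain
$$\|G\|_{H^K\mathsf W'}+[G]\le C\epsilon^{1/2}. \tag{5.2}$$

We look for the solution in the form $\Psi^r+\Phi$, with $\Phi$ small in the norm
$$\|\Phi\|_{\mathcal X}=\|\Phi\|_{H^K\mathsf V}+[\partial_z^4\Phi].$$
Given $\bar\Phi$ with $\|\bar\Phi\|_{\mathcal X}\le\delta$, where $\epsilon\le\delta\ll1$, set
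$$U=\mathcal D(\Psi^r+\bar\Phi),\qquad Q=\mathcal D^2U,\qquad \tau=\mathcal DU|_{z=0}.$$
With $w=\mathcal D^2\Phi$, consider the linear equation
$$\mathcal L\Phi:=JU\,Zw-JQ\big(Z\Phi+\tfrac23\Phi\big)+(Z\Omega^r)\Phi_z-V^rw_z-(w_z/J)_z=G. \tag{5.3}$$
If $\Phi=\bar\Phi$, this is exactly the equation $\mathcal N=0$ for $\Psi^r+\Phi$, wherever $\chi_0=1$.

Write $\mathcal L=MZ+B$, with $M=J(U\mathcal D^2-Q)$. A prime on an operator denotes its commutator with $Z$. A subscript $0$ on an operator denotes its value for $D=0$ and $\bar\Phi=0$.

By (3.1) and (3.2), the operators $M_0$, $B_0$ and all their iterated commutators with $Z$ are bounded from $\mathsf V$ to $\mathsf W'$, uniformly in $t$ and $\epsilon$. The function $\bar\Phi$ enters $M$ and $B$ only through $\mathcal D\bar\Phi$ and $\mathcal D^3\bar\Phi$, and
$$\|\mathcal D\bar\Phi\|_{L^\infty}+\|z^{3/2}\mathcal D^3\bar\Phi\|_{L^2}\le C\|\bar\Phi\|_{\mathsf V}.$$
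With (5.1), this gives
$$\|M-M_0\|_{H^K(\mathsf V\to\mathsf W')}+\|B-B_0\|_{H^K(\mathsf V\to\mathsf W')}\le C\delta, \tag{5.4}$$
where the norm is the sum of the $L^2_t$ operator norms of the commutators of order at most $K$.

### 5.2 The linear estimate

**Lemma 5.1.** *Let $\delta$ be small, independently of $\epsilon$. For $0\le j\le K$ and $G\in H^j\mathsf W'$, equation (5.3) has a unique solution in $L^2\mathsf V$, and*
$$\|\Phi\|_{H^j\mathsf V}\le C\|G\|_{H^j\mathsf W'} .$$
*If $j\ge1$ and $G=0$ for $t\le-1/\epsilon$, then $\Phi=0$ there.*

*Proof.* *Step 1: the multiplier.* Let $a_0,c_0$ be the coefficients of $T_\theta$, evaluated at $\xi_0$. Choose a smooth cutoff $\chi_*(\theta,z)$, equal to $1$ on $\{\theta\ge\pi/3,\ z\le R_0\}$ and supported in $\{\theta\ge\pi/4,\ z\le R_0+1\}$.

On the support of $\chi_*$ we have $Q\ge\kappa$. On the closure of $\{\chi_*<1\}$ we have $U\asymp z$. So we may define
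$$a=a_0+\chi_*\Big(\frac{U/z-\tau}Q-a_0\Big),\qquad c=\frac{\tau+Qa}U,\qquad T\Phi=aw-c\Phi,$$
where $c$ reduces to $1/z$ on $\{\chi_*=1\}$. Then $cU-Qa=\tau$. As in (3.4), the form
$$S(\phi_1,\phi_2)=\int M\phi_1\,T\phi_2\,dz$$
is exactly symmetric.

On $[0,R_1]$ we have $U/z-\tau=z\int_0^1(1-\zeta)Q(\zeta z)\,d\zeta$. The functions $Q$ and $ZQ$ are within $C\delta$ of their unperturbed values in Lipschitz norm. Consequently $(a-a_0)/z$ and $c-c_0$, together with their $Z$-derivatives, are $O(\delta)$ in Lipschitz norm. Moreover $(a-a_0)/z$ vanishes at $z=0$.

For $z\ge R_1$ we have $a=a_0=O(z^4)$. Let $\tilde Q$ be the perturbation of $Q$. Then
$$|c-c_0|\le C\big(\delta/z+z^3|\tilde Q|\big),\qquad |\partial_z(c-c_0)|\le C\big(\delta/z+z^2|\tilde Q|+z^3|\tilde Q_z|\big).$$
The functions $z^{3/2}\tilde Q$ and $z\tilde Q_z$ are $O(\delta)$ in $L^2(R_1,\infty)$. Analogous bounds hold after applying $Z$. Therefore
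$$\sup_t\big(\|T-T_0\|_{\mathsf V\to\mathsf W}+\|T'-T_0'\|_{\mathsf V\to\mathsf W}\big)\le C\delta. \tag{5.5}$$
By Lemma 3.2, $T$ is an isomorphism, with uniformly bounded inverse.

*Step 2: the energy identity.* For $\phi\in H^1\mathsf V$, the symmetry of $S$ gives
$$\langle\mathcal L\phi,T\phi\rangle=\frac12\frac d{dt}S(\phi,\phi)+\mathcal C(\phi), \tag{5.6}$$
$$\mathcal C(\phi)=\langle B\phi,T\phi\rangle-\tfrac12\langle M'\phi,T\phi\rangle-\tfrac12\langle M\phi,T'\phi\rangle+\tfrac16S(\phi,\phi).$$
The form $\mathcal C$ is bounded on $\mathsf V$ at each $t$. By (5.4) and (5.5), it differs by $O(\delta)$ from the unperturbed form $\mathcal C_0$.

To compute $\mathcal C_0$, apply (5.6) to a function that is independent of $t$ in the variables $(t,\xi_0)$, with value $\phi\in\mathsf V_0$. In those variables $\mathcal L_0$ is the linearization at $f_\theta$, and $J\,dz=d\xi_0$. We find
$$\mathcal C_0(\phi)=\mathcal C_\theta(\phi)+\partial_t\theta\Big(\int\big(\partial_\theta f''\,\phi'-\partial_\theta f\,w'\big)T_\theta\phi-\frac12\partial_\theta\!\int M_\theta\phi\,T_\theta\phi\Big).$$
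The expression in large parentheses is $O(\|\phi\|_{\mathsf V}^2)$. This is immediate, except for the term $\int\partial_\theta f\,a\,ww'$, which we integrate by parts. Since $\partial_t\theta=O(\epsilon)$, Lemma 3.1 gives
$$\mathcal C(\phi)\ge\kappa\|\phi\|_{\mathsf V}^2\qquad\text{for all }t. \tag{5.7}$$

*Step 3: the case $j=0$.* Integrating (5.6) in $t$ yields
$$\|\phi\|_{L^2\mathsf V}\le C\|\mathcal L\phi\|_{L^2\mathsf W'} \tag{5.8}$$
for $\phi\in H^1\mathsf V$. The same identity with $\phi=T^{-1}m$ yields $\|m\|_{L^2\mathsf W}\le C\|\mathcal L^*m\|_{L^2\mathsf V'}$ for $m\in H^1\mathsf W$. By the Hahn–Banach theorem, (5.3) has a solution in $L^2\mathsf V$.

Now let $\phi\in L^2\mathsf V$ satisfy $\mathcal L\phi\in L^2\mathsf W'$, and put $\phi_\rho=(1+\rho Z)^{-1}\phi$. Then
$$(1+\rho Z)\mathcal L\phi_\rho=\mathcal L\phi+M'(\phi-\phi_\rho)+\rho B'\phi_\rho .$$
So $\mathcal L\phi_\rho\to\mathcal L\phi$, and (5.8) holds for $\phi$. This proves uniqueness and the estimate for $j=0$.

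*Step 4: higher derivatives.* The operator $M_0'-\frac13M_0$ is of order two in $z$, with rapidly decaying coefficients. It is therefore compact from $\mathsf V$ to $\mathsf W'$. It depends continuously on $(\theta,\partial_t\theta)$, which ranges in a compact set. The operator $M_0$ is injective, by Lemma 3.2. Ehrling's compactness argument and (5.4) then give, for every $\beta>0$,
$$\|M'\phi\|_{\mathsf W'}\le(\beta+C_\beta\delta)\|\phi\|_{\mathsf V}+C_\beta\|M\phi\|_{\mathsf W'}. \tag{5.9}$$

Assume the estimate at order $j-1$. Applying $Z^j$ and $Z^{j-1}$ to (5.3), we get
$$(\mathcal L+jM')Z^j\Phi=G_j,\qquad MZ^j\Phi=\tilde G_j .$$
Both right-hand sides involve at most $j-1$ derivatives of $\Phi$. By (5.4), they are bounded in $L^2\mathsf W'$ by $C\|G\|_{H^j\mathsf W'}$.

Let $Y=(1+\rho Z)^{-1}Z^j\Phi$, which belongs to $L^2\mathsf V$. Then
$$(1+\rho Z)(MY)=\tilde G_j+\rho M'Y,$$
$$(1+\rho Z)(\mathcal L+jM')Y=G_j+\rho Z(M'Y)+\rho\big(B'+(j-1)M''\big)Y .$$
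The operators $(1+\rho Z)^{-1}$ and $\rho Z(1+\rho Z)^{-1}$ are uniformly bounded. Hence (5.8) and (5.9) give
$$\|Y\|_{L^2\mathsf V}\le C_\beta\|G\|_{H^j\mathsf W'}+C\big(\beta+C_\beta(\delta+\rho)\big)\|Y\|_{L^2\mathsf V}.$$
Choose $\beta$ small, then $\delta$ small, and let $\rho\to0$. This proves the estimate at order $j$.

*Step 5: causality.* At $t=-1/\epsilon$ we have $\theta=0$. The unperturbed form $S$ is then $\int za_0w^2+|\phi_z|^2$. Formula (3.4), with $(U,Q,\tau)$ in place of $(f',f''',s)$, shows that the perturbation is at most $C\delta$ times this quantity. So $S\ge0$ at that time. Integrating (5.6) over $t\le-1/\epsilon$ and using (5.7), we find $\Phi=0$ there. ∎

### 5.3 The iteration

Let $\Phi$ solve (5.3). By Lemma 5.1 and (5.2), $\|\Phi\|_{H^K\mathsf V}\le C\epsilon^{1/2}$.

Now read (5.3) as an expression for $(w_z/J)_z$. By (3.1), (3.2) and (5.1), this expression and its $Z$-derivative are $O(\epsilon^{1/2})$ in $L^\infty_tL^2(z^3dz)$. On $(0,R_1)$, the coefficients $U$, $V^r$ and their $Z$-derivatives are $O(z)$. So the same bound holds in $L^\infty_tL^2(0,R_1)$. This bounds $w_z$ and $Zw_z$ on $(0,R_1)$, and the equation then gives the bound in $L^\infty$. Thus
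$$\|\Phi\|_{\mathcal X}\le C\epsilon^{1/2}, \tag{5.10}$$
with $C$ independent of $\bar\Phi$. For small $\epsilon$, the map $\bar\Phi\mapsto\Phi$ preserves the ball of radius $\delta$ in $\mathcal X$.

The difference of two images solves (5.3) with the source $-(M_1-M_2)Z\Phi_2-(B_1-B_2)\Phi_2$. This source is bounded in $H^{K-1}\mathsf W'$ by
$$C\,\|\bar\Phi_1-\bar\Phi_2\|_{H^{K-1}\mathsf V}\,\|\Phi_2\|_{H^K\mathsf V}.$$
So the map is a contraction for the $H^{K-1}\mathsf V$ norm, in which the ball is complete. Its fixed point $\Phi$ satisfies (5.10) and vanishes for $x\le e^{-1/\epsilon}$. We set $\psi_1=x^{2/3}(\Psi^r+\Phi)$ for $e^{-1/\epsilon}\le x\le5$, and $\psi_1=\psi_0$ upstream.

Property (a) follows from (5.1) and (5.10).

For (b), note that $x^{-2/3}\varpi$ is the limit of $\Psi^a-z^2/2+\Phi$ as $z\to\infty$. By (3.2), the functional $\Phi\mapsto\Phi(\infty)$ is continuous on $\mathsf V$.

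For (c), on $1\le x\le5$ we have $G=0$, $\Psi^a=z^2/2$ and $\omega_1-\omega_0=w$. The bound on $\langle\eta\rangle^{4/3}\eta\,\partial_xw$ in $H^{K-1}L^2$ is contained in (5.10), because $7/3\le5/2$. Next, use (5.3) once more to express $(w_z/J)_z$, and apply at most $K-1$ derivatives $Z$. At these orders the derivatives of $V^r$ and of $Z\Phi$ are $O(\min(z,1))$, which compensates the weight $\varrho$ at the wall. All terms therefore lie in $L^2(\langle z\rangle^{8/3}dz)$, with norm $O(\epsilon^{1/2})$. This proves (c).

For (d), subtract the equations for two functions $D$, in the common coordinates $(t,z)$. By Proposition 1 with $j=K-1$, the differences of the quantities (5.1), and of $G$, are bounded at order $K-1$ by $C_\epsilon\|D_1-D_2\|_{\mathcal H^K}$. The contraction estimate above then gives the same bound for $\|\Phi_1-\Phi_2\|_{H^{K-1}\mathsf V}$. Repeating the proofs of (b) and (c) with one derivative less gives (d). ∎

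## 6. Proof of Theorem 1

*Step 1: continuation downstream.* Fix a small $\epsilon$, and let $\|D\|_{\mathcal H^{K+1}}\le r_\epsilon$. Consider
$$\psi_*=\psi_0+\vartheta(\psi_1-\psi_0),$$
in the setting of Proposition 1. This is legitimate, because $F_\epsilon=0$ on the support of $\vartheta$.

The residual $G_*=\mathcal N(\psi_*)$ is supported in $x\in[1,2]\cup[4,5]$. By Proposition 2(c) and Step 3 of Section 4, $\|G_*\|_{\mathcal G^{K-1}}\le C\epsilon^{1/2}$. By uniqueness, $\psi_*$ is the solution of Proposition 1 with data $(D,G_*)$ and $j=K-1$.

Let $\psi_2$ be the solution with data $(D,G_*\mathbf 1_{x<3})$. By causality, $\psi_2=\psi_*$ for $x\le4$. In particular $\psi_2=\psi_1$ for $2\le x\le4$. Therefore
$$\psi=\psi_1\ \text{ for }x\le4,\qquad \psi=\psi_2\ \text{ for }x\ge2$$
defines a solution of (2.3) on the whole half-plane. By (2.4), its pressure gradient is
$$P=-c_0\partial_x^{2/3}D+P_2[D],\qquad P_2[D]=P_1+\partial_x\big(\mathbf 1_{x<3}(1-\vartheta)\varpi\big),$$
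where $P_1$ is associated with $\psi_2$. Propositions 1 and 2 give
$$\|P_2[D]\|_{\mathcal P^{K-1}}\le C_\epsilon,\qquad \|P_2[D_1]-P_2[D_2]\|_{\mathcal P^{K-2}}\le C_\epsilon\|D_1-D_2\|_{\mathcal H^K}. \tag{6.1}$$

*Step 2: the pressure-displacement relation.* It remains to solve $\partial_x|\partial_x|A=\sigma P$ with $D=A+F_1$. This equation reads
$$A=\mathcal R_\sigma\big(P_2[A+F_1]-c_0\partial_x^{2/3}F_1\big), \tag{6.2}$$
where $\mathcal R_\sigma$ has symbol
$$\frac\sigma{ik|k|+\sigma c_0(ik)^{2/3}} .$$
The arguments of the two terms in the denominator differ by $\pi/6$. So the symbol is bounded by $C\sigma/(k^2+\sigma|k|^{2/3})$. For $|k|\ge1$ this is at most $C\sigma k^{-2}$. For $|k|\le1$ it is at most $C\sigma^{1/48}|k|^{-25/36}$. Since $\frac{25}{36}=\frac5{12}+\frac5{18}$, we obtain, for $\sigma\le1$,
$$\|\mathcal R_\sigma\|_{\mathcal P^{j-1}\to\mathcal H^{j+1}}\le C\sigma^{1/48}. \tag{6.3}$$
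For the supersonic relation, $ik|k|$ is replaced by $k^2$ and (6.3) still holds. This justifies Remark 1.2.

Choose $\delta_\epsilon$ so small that $\|F_1\|_{\mathcal H^{K+1}}\le r_\epsilon/2$ and $C_\epsilon\sigma^{1/48}\ll r_\epsilon$. By (6.1) and (6.3), the right-hand side of (6.2) preserves the ball $\|A\|_{\mathcal H^{K+1}}\le r_\epsilon/2$. It is a contraction on this ball for the $\mathcal H^K$ norm. So it has a fixed point $A$, which depends in a Lipschitz way on $F_1$.

Set $p=\sigma^{-1}|\partial_x|A$. Then $p\in H^K$ and $\partial_xp=P$. Thus (1.1) and (2.1) hold, and so does assertion 4.

The first two conditions in (1.2) are built into (2.2) and (2.3). For large $|x|$ we have $|u-y|\le\|n\|_{L^1_\eta}$. This tends to zero as $x\to\pm\infty$, by Step 2 of Section 4 and the Riemann–Lebesgue lemma.

Equation (2.3) expresses $\omega_{\eta\eta}$ in terms of one $x$-derivative and lower-order terms. By induction, each further pair of $\eta$-derivatives costs one $x$-derivative, locally and up to the wall. Hence the solution is of class $C^N$ if $K$ is large enough. Undoing the scaling of Section 2.2 gives a solution of (1.1)–(1.3).

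*Step 3: structure of the flow.* Assertion 1 follows from Proposition 2(a) for $e^{-1/\epsilon}\le x\le5$. For the remaining $x$ it follows from $|\omega-1|\le C\epsilon^{1/2}$.

If $\min g>d_*$, then $\max\theta_\epsilon<\pi/2$. So $f''_{\theta_\epsilon}\ge s(\theta_\epsilon)\ge\kappa$, and assertion 2 follows.

Now let $\min g<d_*$. Then $s(\theta_\epsilon)$ attains a negative value that does not depend on $\epsilon$, so $\min\tau\le-1/C$. Where $\theta_\epsilon\le\pi/3$, we have $\omega>0$ for all $y$.

Where $\theta_\epsilon\ge\pi/3$, Proposition 2(a) shows that $\partial_y\omega>0$ for $\xi\le R_0$. In particular $\partial_xp=\partial_y\omega|_{y=0}>0$ there. It also shows that $\psi>0$ for $\xi\ge R_0$. The function
$$\frac{\psi(x,y)}{y^2}=\int_0^1(1-\zeta)\,\omega(x,\zeta y)\,d\zeta$$
equals $\tau(x)/2$ at the wall and is strictly increasing for $\xi\le R_0$. So $\psi(x,\cdot)$ is positive on $(0,\infty)$ if $\tau(x)\ge0$. If $\tau(x)<0$, it is negative exactly on an interval $(0,h(x))$.

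The set $\{\psi<0\}$ is therefore nonempty and bounded. Every negative level set of $\psi$ is a compact subset of the open half-plane. By Sard's theorem, almost every such level set is a finite union of closed regular curves, and these are streamlines. This proves assertion 3 and completes the proof. ∎

## References

[1] Y. Brenier, Homogeneous hydrostatic flows with convex velocity profiles, *Nonlinearity* 12 (1999).

[2] D. Catherall and K. W. Mangler, The integration of the two-dimensional laminar boundary-layer equations past the point of vanishing skin friction, *J. Fluid Mech.* 26 (1966).

[3] A.-L. Dalibard, F. Marbach and J. Rax, Linear and nonlinear parabolic forward-backward problems, arXiv:2203.11067.

[4] A.-L. Dalibard and N. Masmoudi, Separation for the stationary Prandtl equation, *Publ. Math. IHÉS* 130 (2019).

[5] H. Dietert and D. Gérard-Varet, On the ill-posedness of the triple deck model, arXiv:2105.02053.

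[6] M. Dong, C. Wang, Q. Wu and Z. Zhang, On the classical solution for the steady triple-deck equations, arXiv:2508.12965.

[7] K. G. Duong, T.-E. Ghoul, S. Iyer and Y. Maekawa, Boundary-layer separation beyond the square-root law, arXiv:2610.01689.

[8] L. E. Fraenkel, Laminar flow in symmetrical channels with slightly curved walls, I and II, *Proc. Roy. Soc. A* 267 (1962) and 272 (1963).

[9] D. Gérard-Varet, S. Iyer and Y. Maekawa, Improved well-posedness for the Triple-Deck and related models via concavity, arXiv:2205.15829.

[10] Ph. Gittler, On similarity solutions occurring in the theory of interactive laminar boundary layers, *J. Fluid Mech.* 244 (1992).

[11] S. Goldstein, On laminar boundary-layer flow near a position of separation, *Quart. J. Mech. Appl. Math.* 1 (1948).

[12] Y. Guo and S. Iyer, Validity of steady Prandtl layer expansions, *Comm. Pure Appl. Math.* 76 (2023).

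[13] S. Iyer and Y. Maekawa, Local rigidity of the Couette flow for the stationary Triple-Deck equations, arXiv:2405.10532.

[14] S. Iyer and N. Masmoudi, Reversal in the stationary Prandtl equations, arXiv:2203.02845.

[15] S. Iyer and V. Vicol, Real analytic local well-posedness for the Triple Deck, arXiv:1905.07640.

[16] N. Masmoudi and T. K. Wong, On the $H^s$ theory of hydrostatic Euler equations, *Arch. Ration. Mech. Anal.* 204 (2012).

[17] A. F. Messiter, Boundary-layer flow near the trailing edge of a flat plate, *SIAM J. Appl. Math.* 18 (1970).

[18] W. Shen, Y. Wang and Z. Zhang, Boundary layer separation and local behavior for the steady Prandtl equation, arXiv:1904.08055.

[19] F. T. Smith, P. W. M. Brighton, P. S. Jackson and J. C. R. Hunt, On boundary-layer flow past two-dimensional obstacles, *J. Fluid Mech.* 113 (1981).

[20] K. Stewartson, On the flow near the trailing edge of a flat plate II, *Mathematika* 16 (1969).
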